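\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\la{\langle}
\def\ra{\rangle}
\def\les{\lesssim}
\def\eps{\epsilon}
\def\p{\partial}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Nonequilibrium steady states of cubic NLS]{Nonequilibrium steady states of the cubic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We couple the defocusing cubic nonlinear Schr\"odinger equation (NLS) on the circle to Langevin heat reservoirs at different temperatures, each acting on an arbitrarily small arc. We prove that there is a unique steady state and that the law of the solution converges to it exponentially fast. There is no frequency cutoff, no dissipation outside the reservoirs, and no restriction on the size of the data or of the temperatures. For equal temperatures the steady state is the Gibbs measure. For different temperatures the high frequencies carry heat from the hot reservoirs to the cold ones, although their temperature profile is flat. The solutions have infinite energy. The main step is a dissipation estimate for a modified energy, valid at energy levels above the thermal energy of the modes it retains.
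\end{abstract}

\maketitle

\section{Introduction}
Our subject is the stochastic equation
\begin{equation}\label{nls}
du=-iG(u)\,dt+\sum_{j=1}^\ell\Big(-\Gamma_jG(u)\,dt+\sqrt{\theta_j}\,\chi_jD^{-1}dW_j\Big),\qquad x\in\T=\R/2\pi\Z,
\end{equation}
where
$$
G(u)=-u_{xx}+qu+2|u|^2u,\qquad D=(1-\p_x^2)^{1/2},\qquad \Gamma_j=\chi_jD^{-2}\chi_j .
$$
The potential $q\geq0$ is smooth, the coupling functions $\chi_j\not\equiv0$ are smooth and real, and $\theta_j>0$. The $W_j$ are independent cylindrical Wiener processes on $L^2(\T;\mathbb C)$, regarded as a real Hilbert space.

The first term in \eqref{nls} generates the defocusing cubic NLS, whose Hamiltonian is
$$
H(u)=\int_\T |u_x|^2+q|u|^2+|u|^4\,dx .
$$
The $j$th summand is a heat reservoir at temperature $\theta_j$. It acts only on the support of $\chi_j$, and its friction and noise are balanced so as to preserve the Gibbs measure $e^{-H/\theta_j}du$. The example to keep in mind is that of two short disjoint arcs, one hot and one cold. Then no stationary measure is known in advance, and the first questions are whether one exists, whether it is unique, and whether the system relaxes to it. See \cite{BLR,Eck} for the role of these questions in the theory of heat conduction.

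Let us recall what is known. For finite anharmonic chains they were answered by Eckmann, Pillet and Rey-Bellet \cite{EPR} and by Rey-Bellet and Thomas \cite{RT1}. In \cite{RT2} the latter authors turned to a nonlinear wave equation between two reservoirs. They constructed global rough solutions, and a stationary measure when the temperatures are equal. Steady states of the discrete NLS have been studied numerically, see \cite{ILP}. Hani, Li, Nahmod and Staffilani \cite{HLNS} constructed a nonequilibrium steady state for a system of three modes derived from NLS.

For NLS with a single reservoir acting on the whole torus, relaxation to equilibrium was proved with a frequency cutoff by Lebowitz, Mounaix and Wang \cite{LMW}, and without one by Carlen, Fr\"ohlich and Lebowitz \cite{CFL}. The reservoirs in \eqref{nls} are spatially localized versions of this type of thermostat. There are also mixing theorems for NLS with linear damping and a random force of finite energy. Debussche and Odasso \cite{DO} treated uniform damping, and Chen, Xiang, Zhang and Zhao \cite{CXZZ} treated localized damping and bounded noise. In those models the Hamiltonian is available for a priori bounds, whereas it is infinite on thermal states. To our knowledge, the following is the first construction of a steady state for the untruncated NLS between reservoirs at different temperatures.

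\begin{theorem}\label{thm:main}
Let $\frac25<s<\frac12$. For each $u_0\in H^s(\T)$, equation \eqref{nls} has a unique global solution with $u(0)=u_0$. There is exactly one stationary probability measure $\mu$ on $H^s$. It does not depend on $s$, and $\int\exp(c\|u\|_{H^s}^2)\,d\mu<\infty$ for some $c>0$. Moreover, for every bounded Lipschitz function $f$ on $L^2$,
\begin{equation}\label{mix}
\Big|\EE f(u(t))-\int f\,d\mu\Big|\leq Ce^{-ct}\big(\|f\|_\infty+\operatorname{Lip}f\big),\qquad t\geq0 .
\end{equation}
Here $c>0$ is independent of $u_0$, and $C$ is uniform for $u_0$ in bounded subsets of $H^s$.
\end{theorem}

To describe $\mu$ we regularize with $I_\kappa=\kappa(\kappa+\p_x)^{-1}$. Let $\cL_j$ be the generator of the $j$th reservoir, see \eqref{Lj}. We define the local temperature at resolution $\kappa$, and the mean power supplied by that reservoir, by
$$
\Theta_\kappa(x)=\frac2\kappa\int|\p_xI_\kappa u(x)|^2\,d\mu(u),\qquad \mathcal J_j(\kappa)=\int\cL_j(H\circ I_\kappa)\,d\mu .
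$$

\begin{theorem}\label{thm:flux}
i) If all $\theta_j$ are equal to $\theta$, then $\mu$ is the Gibbs measure at temperature $\theta$.\\
ii) In general, put $\bar\theta=\sum_j\theta_j\|\chi_j\|_{L^2}^2/\sum_j\|\chi_j\|_{L^2}^2$. Then, as $\kappa\to\infty$,
$$
\Theta_\kappa\to\bar\theta\ \text{ in }\mathcal D'(\T),\qquad \kappa^{-1}\mathcal J_j(\kappa)\to(\theta_j-\bar\theta)\|\chi_j\|_{L^2}^2 .
$$
\end{theorem}

Thus the high frequencies conduct heat without a temperature gradient, in contrast with Fourier's law. The current grows linearly with $\kappa$ because the reservoirs exchange energy with all modes at comparable rates. Our proofs do not use complete integrability, but they do use that the nonlinearity is cubic. We do not treat higher powers, or reservoirs attached at a single point.

The main obstacle is the following. If we truncate the energy at frequency $R$, the noise feeds it at a rate of order $R$, while the friction removes a fixed fraction of it per unit time. Hence we need an almost conservation law at energies much larger than $R$. We obtain one for energies $o(R^{6/5})$ by the $I$-method with a correction term \cite{CKSTT}; see \cite{CLO} for the $I$-method in the presence of noise. Our multiplier and correction are those appearing in the expansion of the perturbation determinant \cite{KVZ}. A momentum identity then brings the energy to the reservoirs.

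For the convergence we combine the gradient estimate approach of Hairer and Mattingly \cite{HM1,HM2} with control of the linearized equation, as in Shirikyan \cite{Sh} and Kuksin, Nersesyan and Shirikyan \cite{KNS}. Only finitely many directions have to be controlled, because nonresonant interactions act compactly. This is a qualitative form of the nonlinear smoothing of Erdo\u gan and Tzirakis \cite{ET}. Related arguments were used for stabilization in \cite{DGL,La} and for mixing in \cite{CXZZ}.

The paper is arranged as follows. Section~\ref{sec:sol} contains the definition of a solution and the local theory. In Section~\ref{sec:apriori} we estimate the modified energy and then the linearized flow. In Section~\ref{sec:global} we obtain global solutions and a Lyapunov function, and show that the origin is accessible. The two theorems are proved in Section~\ref{sec:proofs}. The Appendix contains a unique continuation lemma and a lemma on Gaussian measures.

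\subsection{Notation}
We write $\p=\p_x$, $\|\cdot\|_p=\|\cdot\|_{L^p(\T)}$, $(f,g)=\re\int_\T f\bar g$, $\la n\ra=\sqrt{1+n^2}$, and
$$
\cN(u)=2|u|^2u,\qquad \Gamma=\sum_j\Gamma_j,\qquad \chi=\Big(\sum_j\chi_j^2\Big)^{1/2},\qquad \gamma=\frac1{2\pi}\int_\T\chi^2 .
$$
The projection on frequencies $|n|\leq N$ is $\Pi_N$. Linear maps are real linear, and $\Phi'(u)[h]$ is the derivative of a functional $\Phi$ in the direction $h$. By the product rule,
\begin{equation}\label{order}
-D^{-2}\chi_j\p^2-\chi_j\quad\text{is bounded from $L^2$ to $H^1$.}
\end{equation}
We fix $s\in(\frac25,\frac12)$ and put $\sigma=2-2s\in(1,\frac65)$. Constants may depend on $s,q,\chi_j,\theta_j$.

\section{Notion of a solution}\label{sec:sol}
Let $Y^r_T=C([0,T];H^r)\cap L^4([0,T];W^{r,4})$ for $r\in\{0,s\}$. Bourgain's embedding $X^{0,3/8}\subset L^4$ \cite{Bo1}, duality and the Christ--Kiselev lemma \cite{CK} give the following estimate. If $w_t=iw_{xx}+f_1+f_2$ on $[a,a+\tau]$ with $\tau\leq1$, then on this interval
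\begin{equation}\label{str}
\|w\|_{L^\infty_tL^2_x}+\tau^{-1/8}\|w\|_{L^4_{t,x}}\les\|w(a)\|_2+\|f_1\|_{L^1_tL^2_x}+\tau^{1/8}\|f_2\|_{L^{4/3}_{t,x}} .
\end{equation}
Consider the stochastic convolution
$$
z(t)=\sum_j\sqrt{\theta_j}\int_0^te^{i(t-t')\p^2}\chi_jD^{-1}dW_j(t').
$$
Since $\sum_n\la n\ra^{2s-2}<\infty$, the operators $\chi_jD^{-1}$ are Hilbert--Schmidt from $L^2$ to $H^s$, and the variance of $D^sz(t,x)$ is bounded on $[0,T]\times\T$. So the law of $z$ is a centered Gaussian measure on the separable Banach space $Y^s_T$. Its Cameron--Martin space contains the space $\mathcal H_T$ of functions
\begin{equation}\label{CM}
\sum_j\int_0^te^{i(t-t')\p^2}\chi_jf_j(t')\,dt',\qquad f_j\in C^\infty([0,T]\times\T).
\end{equation}
By a solution of \eqref{nls} on $[0,T]$ we mean a solution $u\in Y_T^0$ of
\begin{equation}\label{duh}
u(t)=e^{it\p^2}u_0+z(t)+\int_0^te^{i(t-t')\p^2}\big[\Gamma u_{xx}-(i+\Gamma)(qu+\cN(u))\big]\,dt' .
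\end{equation}
This equation makes sense for any fixed $z\in Y^0_T$. Let $\mathcal O_T$ be the set of $(u_0,z)\in L^2\times Y^0_T$ for which it has a solution, and write $U_T(u_0,z)=u(T)$.

\begin{proposition}\label{prop:local}
i) The solution is unique, $\mathcal O_T$ is open, and $(u_0,z)\mapsto u$ is $C^1$ from $\mathcal O_T$ to $Y^0_T$.\\
ii) If $(u_0,z)\in H^s\times Y_T^s$, then the solution exists locally, belongs to $Y^s$ on compact intervals of existence, and continues as long as its $H^s$ norm is bounded. If $\|u\|_{Y^s_T}\leq A$, then the solution map into $Y^s_T$ is defined and Lipschitz on a ball about $(u_0,z)$ in $H^s\times Y^s_T$, with radius and Lipschitz constant depending only on $A,T$.\\
iii) Put $\Lambda(u_0,z)=\exp\big(C_T(1+\|u\|^4_{L^4([0,T]\times\T)})^{2/3}\big)$. For a suitable $C_T$,
\begin{equation}\label{lip}
\|U_T(u_0,z)-U_T(v_0,z)\|_2\leq\Lambda(u_0,z)\Lambda(v_0,z)\|u_0-v_0\|_2 .
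\end{equation}
\end{proposition}
\begin{proof}
For $r\in\{0,s\}$, the operator $\Gamma\p^2$ is bounded on $H^r$, the operator $\Gamma$ is bounded on $W^{r,4/3}$, and $\|\cN(u)\|_{W^{r,4/3}}\les\|u\|_4^2\|u\|_{W^{r,4}}$. With \eqref{str}, parts i) and ii) follow from the contraction principle on short intervals.

For iii), let $Z=1+\int_0^T\int_\T(|u|^4+|v|^4)$. Given an integer $n\geq T$, divide $[0,T]$ into at most $2n$ intervals of length at most $T/n$, each contributing at most $Z/n$ to this integral. When we apply \eqref{str} to $u-v$, its left side reappears on the right with the factor $C(T/n+(T/n)^{1/4}(Z/n)^{1/2})$. This is at most $\frac12$ for some $n\les_TZ^{2/3}$. Then $\|u-v\|_2$ grows by a bounded factor on each interval, which gives \eqref{lip}.
\end{proof}

By uniqueness and the independence of the increments of $W_j$, the solutions of \eqref{nls} form a Markov process in $H^s$. We show below that they are global, and we write $\cP_tf(u_0)=\EE f(u(t))$.

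\section{A priori estimates}\label{sec:apriori}

\subsection{Estimates for the modified energy}
Let $\kappa\geq1$, $I=I_\kappa$ and $m=I^*I=(1-\kappa^{-2}\p^2)^{-1}$. Since $If(x)=\int_0^\infty\kappa e^{-\kappa y}f(x-y)\,dy$, both $I$ and $I^*$ are contractions on every $L^p$. We have
\begin{equation}\label{ident}
\p I=\kappa(1-I)=\p m+\kappa(1-m),\qquad -\p^2m=\kappa^2(1-m),\qquad \|[\p I,\psi]\|_{L^2\to L^2}\leq\|\psi'\|_\infty .
\end{equation}
Set
$$
\|u\|_{(\kappa)}^2=\|\p Iu\|_2^2+\|u\|_2^2,\qquad e_\kappa(u)=\|u\|_{(\kappa)}^2+\|u\|_4^4,
$$
so that $\|u\|_{(\kappa)}\les\min(\|u\|_{H^1},\kappa\|u\|_2)$. The modified energy is
$$
E_\kappa(u)=\|u\|_{(\kappa)}^2+Q_\kappa(u),\qquad Q_\kappa(u)=\re\int_\T u\,(Iu)\,\big(\overline{I^*u}\big)^2 .
$$
We write $r_\kappa=E_\kappa-e_\kappa=Q_\kappa-\|u\|_4^4$, and
$$
b=\|u\|_6,\qquad \delta=\int_0^\infty\kappa e^{-\kappa y}\|u(\cdot-y)-u\|_6\,dy\leq2b .
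$$

\begin{lemma}\label{lem:nf}
For trigonometric polynomials $u$,
\begin{equation}\label{L0E}
E_\kappa'(u)[-iG(u)]=-2\big(\p Iu,\,i[\p I,q]u\big)-r_\kappa'(u)\big[iqu+i\cN(u)\big].
\end{equation}
Moreover, for $u\in L^6$, uniformly in $\kappa$,
\begin{equation}\label{rem}
|r_\kappa'(u)[h]|\les\delta b^2\|h\|_2,\qquad |r_\kappa'(u)[i\cN(u)]|\les\delta^2b^4 .
\end{equation}
\end{lemma}
\begin{proof}
Let $u=\sum a_ne^{inx}$, and let $\omega(n)=\kappa^2-\kappa^3\re(\kappa+in)^{-1}$ be the symbol of $-\p^2m$. For a function $K$ on the set $n_1+n_3=n_2+n_4$, put
$$
S(K)=2\pi\sum K\,a_{n_1}\bar a_{n_2}a_{n_3}\bar a_{n_4}.
$$
Write $\zeta_k=\kappa+in_k$ and $\Omega=n_1^2-n_2^2+n_3^2-n_4^2$. On this set $\zeta_1+\zeta_3=\zeta_2+\zeta_4$ and $\zeta_1\zeta_3-\zeta_2\zeta_4=\Omega/2$. Therefore
$$
\omega(n_1)-\omega(n_2)+\omega(n_3)-\omega(n_4)=\Omega K,\qquad K=\re\frac{\kappa^3(\zeta_1+\zeta_3)}{2\zeta_1\zeta_2\zeta_3\zeta_4}.
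$$
By symmetrization, $Q_\kappa=S(K)$, and the derivative of $\|\p Iu\|_2^2$ in the direction $-i\cN(u)$ is $iS(\Omega K)$. This cancels $Q_\kappa'(u)[iu_{xx}]=-iS(\Omega K)$. The derivative of $\|u\|_{(\kappa)}^2$ in the direction $iu_{xx}$ vanishes. So do those of $\|u\|_2^2$ and $\|u\|_4^4$ in the directions $iqu$ and $i\cN(u)$. This proves \eqref{L0E}.

Let $\alpha=u-Iu=\kappa^{-1}\p Iu$ and $\beta=u-I^*u=-\kappa^{-1}\p I^*u$. Expanding $\re\int u(u-\alpha)(\bar u-\bar\beta)^2$, we see that the part of $r_\kappa$ linear in $\alpha,\beta$ is $-\frac12(\alpha+2\beta,\cN(u))$. Since $(\p f,\cN(f))=0$,
$$
(\alpha,\cN(u))=(\alpha,\cN(u)-\cN(u-\alpha)),
$$
and likewise for $\beta$. Hence $r_\kappa$ is a linear combination of integrals of quartic monomials in $u,\alpha,\beta$ and their conjugates, each with at least two factors from $\alpha,\beta,\bar\alpha,\bar\beta$. We have
\begin{equation}\label{small}
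\|\alpha\|_6+\|\beta\|_6\les\delta,\qquad \|(1-I)\cN(u)\|_2+\|(1-I^*)\cN(u)\|_2\les\delta b^2 .
\end{equation}
If the derivative falls on a factor $u$, H\"older's inequality gives the bound $\delta^2b\|h\|_2$. If it falls on $\alpha$ or $\beta$, it gives $\delta b^2\|(1-I)h\|_2$. Both parts of \eqref{rem} follow.
\end{proof}

For a smooth real function $\phi$ on $\T$ we also use the momentum
$$
P_\kappa(u)=\int_\T\phi\,\im(\bar p\,p_x),\qquad p=Iu .
$$
Integration by parts gives
\begin{equation}\label{dP}
|P_\kappa'(u)[h]|\les\min\big(\|u\|_{(\kappa)}\|h\|_2,\ \|u\|_2\|h\|_{(\kappa)}\big),
\end{equation}
and, for trigonometric polynomials,
\begin{equation}\label{L0P}
P_\kappa'(u)[-iG(u)]=2\int\phi'|p_x|^2-\frac12\int\phi'''|p|^2-P_\kappa'(u)\big[iqu+i\cN(u)\big].
\end{equation}
The right sides of \eqref{L0E} and \eqref{L0P} are continuous on $H^s\subset L^6$. We denote them by $\cL_0E_\kappa$ and $\cL_0P_\kappa$. For $1\leq j\leq\ell$ let
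\begin{equation}\label{Lj}
\cL_j\Phi(u)=-\Phi'(u)[\Gamma_jG(u)]+\frac{\theta_j}2\sum_h\Phi''(u)[h,h],
\end{equation}
where $h$ runs over the functions $h_n=\chi_je^{inx}/(\sqrt{2\pi}\la n\ra)$ and $ih_n$, $n\in\Z$. Note that
\begin{equation}\label{hn}
\|h_n\|_\infty\les\la n\ra^{-1},\qquad \|h_n\|_{(\kappa)}\les\min(1,\kappa/\la n\ra).
\end{equation}
Both $E_\kappa$ and $P_\kappa$ are continuous polynomials on $L^2$. If $\Phi$ is a linear combination of them, we apply It\^o's formula to $\Phi(\Pi_Nu)$ and let $N\to\infty$. Along $H^s$ solutions this gives
\begin{equation}\label{ito}
d\Phi(u)=\sum_{j=0}^\ell\cL_j\Phi(u)\,dt+\sum_{j=1}^\ell\sqrt{\theta_j}\,\Phi'(u)[\chi_jD^{-1}dW_j].
\end{equation}

Now let $R\geq 1$ be dyadic. Summing over dyadic $\kappa$, define
\begin{equation}\label{ER}
\cE_R(u)=\sum_{\kappa\geq R}\Big(\frac R\kappa\Big)^\sigma e_\kappa(u)\approx\sum_n\la n\ra^2\min\Big(1,\frac R{\la n\ra}\Big)^\sigma|\widehat u(n)|^2+\|u\|_4^4 .
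\end{equation}
This is a continuous convex function on $H^s$, and $\|u\|_{H^s}^2\les\cE_R(u)$.

\begin{proposition}\label{prop:drift}
There are $R_0,c,C>0$ with the following property. For each dyadic $R\geq R_0$ there are functionals $F$ and $\mathcal D\geq0$ on $H^s$ such that $\frac12\cE_R\leq F\leq2\cE_R$ on the set $\{\cE_R\leq8R^\sigma\}$, and while a solution stays in this set,
\begin{equation}\label{drift}
dF\leq\big(-cF-c\mathcal D+C\|u\|_2^2+CR\big)\,dt+dM,\qquad d\la M\ra\leq C(F+\mathcal D)\,dt,
\end{equation}
where $M$ is a continuous local martingale. For solutions of \eqref{duh} with $z=0$, the same inequality holds without the terms $CR$ and $dM$.
\end{proposition}
\begin{proof}
Write $\cE=\cE_R(u)\leq8R^\sigma$ and let $\kappa\geq R$. In this proof $o(1)$ tends to zero as $R\to\infty$, uniformly in $\kappa$ and $u$.

\emph{Step 1: the error terms.} We have $|e^{iny}-1|\les(1+\kappa|y|)\min(1,|n|/R)$. So the embedding $H^{1/3}\subset L^6$ and \eqref{ER} give $\delta\les R^{-2/3}\cE^{1/2}$. The inequality $\|f\|_\infty^3\les\|f\|_4^2\|f\|_{H^1}$ gives $\|I_Ru\|_6^6\les\cE^{5/3}$. Thus $b\les\cE^{5/18}+R^{-2/3}\cE^{1/2}\les\cE^{5/18}$. Also
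$$
\|(1-m)u\|_2\leq\|(1-I)u\|_2\leq\|(1-I_R)u\|_2\leq R^{-1}\cE^{1/2}.
$$
Since $\sigma<\frac65$, we conclude that
\begin{equation}\label{err}
\delta b^2\les(R^{-6/5}\cE)^{5/9}\cE^{1/2}=o(1)\cE^{1/2},\qquad b^3\|(1-I)u\|_2\les R^{-1}\cE^{4/3}=o(1)\cE .
\end{equation}
By Lemma~\ref{lem:nf}, $r_\kappa(u)=\frac14r_\kappa'(u)[u]=o(1)\cE$, and
\begin{equation}\label{s1}
|\cL_0E_\kappa|\leq C\|u\|_2\,e_\kappa^{1/2}+o(1)\cE .
\end{equation}

\emph{Step 2: the friction.} Let $w=mu$, $v=u-w$, and
$$
G_\kappa=-w_{xx}+u+\cN(u),\qquad g_j=D^{-1}\chi_jG_\kappa,\qquad d_\kappa=\sum_j\|g_j\|_2^2+\kappa^2\|\chi v\|_2^2 .
$$
Then $e_\kappa'(u)[h]=2(G_\kappa,h)$ and $G(u)=G_\kappa-v_{xx}+(q-1)u$. By \eqref{order},
$$
\Gamma G(u)=\sum_j\chi_jD^{-1}(g_j+f_j)+\chi^2v,\qquad \|f_j\|_2\les\|u\|_2 .
$$
In particular
\begin{equation}\label{GG}
\|\Gamma G(u)\|_{(\kappa)}\les d_\kappa^{1/2}+\|u\|_2 .
\end{equation}
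Since $-w_{xx}=\kappa^2v$, we also have
$$
(G_\kappa,\Gamma G(u))=d_\kappa+\sum_j(g_j,f_j)+(u+\cN(u),\chi^2v).
$$
Using \eqref{rem}, \eqref{err} and \eqref{GG}, we obtain for large $R$
\begin{equation}\label{s2}
-E_\kappa'(u)[\Gamma G(u)]\leq-d_\kappa+C\|u\|_2^2+o(1)\cE .
\end{equation}
The quantity $d_\kappa$ controls the energy in the reservoirs. Indeed, by integration by parts and \eqref{err},
$$
\sum_j(g_j,D(\chi_jw))=(G_\kappa,\chi^2w)=\int\chi^2\big(|w_x|^2+2|u|^4\big)+O(\|u\|_2^2)+o(1)\cE .
$$
The left side is $O\big(d_\kappa^{1/2}(\|\chi w_x\|_2+\|u\|_2)\big)$, and $p_x=w_x+\kappa v$ by \eqref{ident}. Hence
\begin{equation}\label{loc}
\int\chi^2\big(|p_x|^2+|u|^4\big)\les d_\kappa+\|u\|_2^2+o(1)\cE .
\end{equation}

\emph{Step 3: the momentum.} Choose $\phi$ with $\phi'=\gamma^{-1}\chi^2-1$, a function of mean zero. The derivative of $\int\phi\im(\bar pp_x)$ with respect to $p$ in the direction $-i\cN(p)$ is $\int\phi'|p|^4$. By \eqref{small}, $\|I\cN(u)-\cN(p)\|_2\les\delta b^2$. Also $\||p|^4-|u|^4\|_1\les b^3\|(1-I)u\|_2$. So \eqref{err} gives
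$$
-P_\kappa'(u)[i\cN(u)]=\int\phi'|u|^4+o(1)(\cE+e_\kappa).
$$
We insert this in \eqref{L0P} and use \eqref{dP}, \eqref{GG} and \eqref{loc}. For large $R$,
\begin{equation}\label{s3}
\cL_0P_\kappa-P_\kappa'(u)[\Gamma G(u)]\leq-\tfrac12e_\kappa+Cd_\kappa+C\|u\|_2^2+o(1)\cE .
\end{equation}

\emph{Step 4: summation.} Let $F_\kappa=E_\kappa+\lambda P_\kappa$. Fix $\lambda>0$ so small that $\lambda|P_\kappa|\leq\frac14e_\kappa$ and $\lambda C\leq\frac12$, with $C$ from \eqref{s3}. We have
$$
|F_\kappa''(u)[h,h]|\les\|h\|_{(\kappa)}^2+\|u\|_2^2\|h\|_\infty^2 .
$$
By \eqref{hn}, the second order terms in \eqref{Lj} are therefore $O(\kappa+\|u\|_2^2)$. Together with \eqref{s1}, \eqref{s2} and \eqref{s3}, this yields
$$
\sum_{j=0}^\ell\cL_jF_\kappa\leq-c(e_\kappa+d_\kappa)+C\|u\|_2^2+C\kappa+o(1)\cE .
$$
The term $C\kappa$ comes only from the noise. By \eqref{rem}, \eqref{dP} and \eqref{err},
$$
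|F_\kappa'(u)[\chi_jD^{-1}f]|\leq2|(g_j,f)|+C\cE^{1/2}\|f\|_2\les(d_\kappa+\cE)^{1/2}\|f\|_2 .
$$
Put $F=\sum_{\kappa\geq R}(R/\kappa)^\sigma F_\kappa$ and $\mathcal D=\sum_{\kappa\geq R}(R/\kappa)^\sigma d_\kappa$. These series converge uniformly on compact subsets of $H^s$, because $|F_\kappa|+d_\kappa\les\|u\|_{(\kappa)}^2+1+b^6$. By the last display the corresponding series of stochastic integrals converges as well, and its sum satisfies the bound on $\la M\ra$. Finally $\sum_{\kappa\geq R}(R/\kappa)^\sigma\kappa\les R$, since $\sigma>1$. We sum \eqref{ito} over $\kappa$ and take $R_0$ large to absorb the terms $o(1)\cE$.
\end{proof}

\subsection{Estimates for the linearized equation}
Fix $(u_0,z)\in\mathcal O_T\cap(H^s\times Y_T^s)$, with solution $u$. Let $J:L^2\to L^2$ and $B:Y^0_T\to L^2$ be the partial derivatives of $U_T$ at this point. The linearized equation is
\begin{equation}\label{lin}
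w_t=iw_{xx}+\Gamma w_{xx}-(i+\Gamma)\mathcal Mw,\qquad \mathcal Mw=qw+4|u|^2w+2u^2\bar w .
\end{equation}
The next lemma says that the nonlinearity does not affect the decay rate of high frequencies.

\begin{lemma}\label{lem:ess}
We have $\limsup_{N\to\infty}\|J(1-\Pi_N)\|\leq e^{-\gamma T}$.
\end{lemma}
\begin{proof}
Let $w_k$ solve \eqref{lin}, with $\|w_k(0)\|_2=1$ and $w_k(0)\rightharpoonup0$. It suffices to show that $\|w_k(T)\|_2\to e^{-\gamma T}$. The sequence $w_k$ is bounded in $Y^0_T$, and $w_k(t)\rightharpoonup0$ for each $t$. By \eqref{str}, the functions $e^{-it\p^2}w_k=\sum_na^k_n(t)e^{inx}$ are bounded in $C^{1/8}([0,T];L^2)$.

The $l$th Fourier coefficients of $w_k^2$ and $|w_k|^2$ are
$$
\sum_na_n^ka_{l-n}^k\,e^{-it(n^2+(l-n)^2)},\qquad \sum_na^k_{n+l}\overline{a^k_n}\,e^{-it(2nl+l^2)} .
$$
Fix $l$, with $l\neq0$ in the second sum. We claim that the integrals of these sums over any subinterval of $[0,T]$ tend to zero. By the H\"older bound we may, with a uniformly small error, freeze $a^k$ on the intervals of a fixed fine partition. The phases tend to infinity with $|n|$, so after integration the terms with $|n|>N$ contribute $O(1/N)$. Each of the remaining terms tends to zero by weak convergence. This proves the claim.

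It follows that $w_k^2$ and $|w_k|^2-\frac1{2\pi}\|w_k\|_2^2$ tend to zero weakly in $L^2_{t,x}$. Now
$$
\frac12\frac d{dt}\|w_k\|_2^2=-\int\chi^2|w_k|^2-2(iu^2\bar w_k,w_k)+\big((\Gamma\p^2+\chi^2)w_k,w_k\big)-(\mathcal Mw_k,\Gamma w_k).
$$
The time integral of the second term on the right tends to zero, since $u^2\in L^2_{t,x}$. So do those of the last two, since $\Gamma\p^2+\chi^2:L^2\to L^2$ and $\Gamma:L^2\to L^4$ are compact. Hence
$$
\|w_k(t)\|_2^2-1+2\gamma\int_0^t\|w_k\|_2^2\,dt'\to0
$$
for every $t\leq T$, and the left side is uniformly bounded. Solving this integral equation gives $\|w_k(T)\|_2^2\to e^{-2\gamma T}$.
\end{proof}

\begin{proposition}\label{prop:control}
There is a bounded finite rank operator $S:L^2\to\mathcal H_T$ such that $\|J+BS\|<2e^{-\gamma T}$.
\end{proposition}
\begin{proof}
We first show that $B\mathcal H_T$ is dense in $L^2$. The image of \eqref{CM} under $B$ is $w(T)$, where $w$ solves \eqref{lin} with zero data and source $\sum\chi_jf_j$. Suppose that $\psi_T$ is orthogonal to $B\mathcal H_T$. Let $\psi\in Y^0_T$ solve the adjoint equation
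$$
\psi_t=i\psi_{xx}-\p^2\Gamma\psi+\mathcal M(\Gamma-i)\psi,\qquad\psi(T)=\psi_T .
$$
Then $0=(w(T),\psi_T)=\sum_j\int_0^T(\chi_jf_j,\psi)\,dt$ for all $f_j$. So $\chi_j\psi=0$ for each $j$. Consequently $\Gamma\psi=0$, and $|\psi_t-i\psi_{xx}|\les(1+\|u(t)\|_\infty^2)|\psi|$. The coefficient is in $L^2(0,T)$, because $W^{s,4}\subset L^\infty$. Lemma~\ref{lem:uc} gives $\psi_T=0$.

Choose $N$ with $\|J(1-\Pi_N)\|<\frac32e^{-\gamma T}$. By density we can define $S=S\Pi_N$ on a basis of $\Pi_NL^2$ so that $\|J\Pi_N+BS\|<\frac12e^{-\gamma T}$.
\end{proof}

\section{Global theory: a Lyapunov function}\label{sec:global}
Take $R_0$ dyadic. For $u\in H^s$, the quantity $R^{-\sigma}\cE_R(u)$ is the tail of a convergent series. Let $\rho(u)$ be the least dyadic $R\geq R_0$ with $\cE_R(u)<R^\sigma$, and put
$$
V(u)=\exp\big(\eta\,\rho(u)^\sigma\big).
$$
The sublevel sets of $V$ are open, convex and bounded in $H^s$. In particular $V$ is upper semicontinuous on $H^s$. Also $\|u\|_{H^s}^2\les\log V(u)$.

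\begin{proposition}\label{prop:lyap}
Solutions with data in $H^s$ are almost surely global. If $R_0$ is large and $\eta>0$ is small, there are $T_0,C>0$ such that
\begin{equation}\label{lyap}
\cP_t(V^4)\leq CV^2\qquad\text{for all }t\geq T_0 .
\end{equation}
Moreover, for all $T,k>0$, the quantity $\Lambda$ in \eqref{lip} satisfies
\begin{equation}\label{lam}
\EE\,\Lambda(u_0,z)^k\leq C_{T,k}V(u_0).
\end{equation}
\end{proposition}
\begin{proof}
Let $R\geq\rho(u_0)$ be dyadic, and let $\tau_R$ be the first time at which $\cE_R(u)=8R^\sigma$. The solution exists up to this time. Since $\|u\|_2^2\les\cE_R^{1/2}$, after changing constants we can write \eqref{drift} for $t\leq\tau_R$ as
$$
dF\leq c(-2F-\mathcal D+C_1R)\,dt+dM .
$$
Enlarge $R_0$ so that $C_1R\leq R^\sigma/16$. By It\^o's formula, for a small $a>0$ independent of $T$ and $R$, the process
$$
X_t=\exp\big(ae^{c(t-T)}(F(u(t))-C_1R)\big),
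$$
stopped at $\tau_R$, is a supermartingale on $[0,T]$. We have $\log X_0\leq2ae^{-cT}R^\sigma$, whereas $\log X_{\tau_R}\geq3ae^{-cT}R^\sigma$. Therefore
\begin{equation}\label{exit}
\PP(\tau_R\leq T)\leq\exp(-ae^{-cT}R^\sigma).
\end{equation}
Letting $R\to\infty$ proves global existence. On the event $\tau_R>T$ we have $\log\Lambda\les_TR^{2\sigma/3}$. Summing \eqref{exit} over dyadic $R\geq\rho(u_0)$ now gives \eqref{lam}.

Choose $T_0$ with $2e^{-cT_0}\leq\frac1{32}$, and let $T\in[T_0,2T_0]$. If $\tau_R>T$ and $\cE_R(u(T))\geq R^\sigma/4$, then $\log X_T\geq aR^\sigma/16$. This event has probability at most $\exp(-aR^\sigma/32)$. On the other hand, $\cE_R<R^\sigma/4$ implies
$$
\cE_{R/2}=e_{R/2}+2^{-\sigma}\cE_R\leq(1+2^{-\sigma})\cE_R<(R/2)^\sigma .
$$
Hence, for some $a'>0$,
$$
\PP\big(\rho(u(T))\geq R\big)\leq2e^{-a'R^\sigma}\qquad\text{for all dyadic }R\geq\max(\rho(u_0),2R_0).
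$$
With $\eta=a'/8$ this gives $\cP_T(V^4)\leq V^2+C$. Any $t\geq T_0$ is a sum of such times $T$, and \eqref{lyap} follows from the Markov property and Jensen's inequality.
\end{proof}

\begin{proposition}\label{prop:irr}
Let $A,\eps>0$. For every sufficiently large $t$ there is $p_0>0$ such that $\PP(\|u(t)\|_{H^s}<\eps)\geq p_0$ whenever $V(u_0)\leq A$.
\end{proposition}
\begin{proof}
The law of $z$ charges every ball about the origin of $Y^s_t$. By Proposition~\ref{prop:local} ii), it suffices to show that the solutions with $z=0$ are bounded and tend to zero in $H^s$, uniformly for $\rho(u_0)\leq R_1$. For these solutions and $R\geq R_1$, the function $X_t$ above is nonincreasing. So $\tau_R=\infty$, and Proposition~\ref{prop:drift} gives
\begin{equation}\label{det}
\cE_R(u(t))\les e^{-ct}R^\sigma+\int_0^te^{-c(t-t')}\|u(t')\|_2^2\,dt' .
\end{equation}
Thus it is enough to prove uniform decay in $L^2$.

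If this fails, there are such solutions $u_k$ and times $t_k\to\infty$ with $\inf_k\|u_k(t_k)\|_2>0$. The $u_k$ are bounded in $H^s$, and their time derivatives are bounded in $H^{-2}$. So a subsequence of $u_k(t_k+\cdot)$ converges in $C_{\rm loc}(\R;H^{1/3})$ to a solution of $u_t=-(i+\Gamma)G(u)$, bounded in $L^2$, with $u(0)\neq0$. Letting $k\to\infty$ and then $R\to\infty$ in \eqref{det}, we obtain
\begin{equation}\label{H1}
\|u(t)\|_{H^1}^2\les\int_{-\infty}^te^{-c(t-t')}\|u(t')\|_2^2\,dt' .
\end{equation}
Hence $u\in L^\infty(\R;H^1)$, and
$$
\frac d{dt}H(u)=-2\sum_j\|D^{-1}\chi_jG(u)\|_2^2 .
$$
To justify this identity, differentiate $H(\Pi_Nu)$ and note that $\Pi_NG(u)-G(\Pi_Nu)\to0$ boundedly in $H^1$. Since $H(u)$ is bounded, the right side is integrable on $\R$.

Let $v\in L^\infty(\R;H^1)$ be any limit of $u(\cdot-t_k')$ with $t_k'\to\infty$. Then $\chi_jG(v)=0$ for all $j$. So $v_t=-iG(v)$, and $v_t$ vanishes on an arc. By Lemma~\ref{lem:uc}, applied to $v(\cdot+t')-v$, the function $v$ is independent of time. Thus $(G(v),v)=0$, which forces $v=0$. We have shown that $\|u(t)\|_2\to0$ as $t\to-\infty$. By \eqref{H1}, also $H(u(t))\to0$. As $H(u)$ is nonincreasing, $u=0$, a contradiction.
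\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:flux}}\label{sec:proofs}
For a bounded function $f$ on $H^s$ and $0<\beta\leq1$, put
$$
[f]=\sup_{u\neq v}\frac{|f(u)-f(v)|}{\max(V(u),V(v))\|u-v\|_2},\qquad \osc_\beta f=\sup_{u,v}\frac{|f(u)-f(v)|}{2+\beta V(u)+\beta V(v)} .
$$
If $[f]<\infty$, then $f$ is continuous on $H^s$. By \eqref{lyap}, there is $C_2\geq1$ such that
\begin{equation}\label{lyap2}
\cP_tV\leq\tfrac12V+C_2,\qquad \osc_1\cP_tf\les\osc_1f\qquad\text{uniformly for }t\geq T_0 .
\end{equation}

\begin{proposition}\label{prop:grad}
There are $T\geq T_0$ and $C>0$ such that $[\cP_Tf]\leq\frac12[f]+C\osc_1f$ for all bounded $f$ with $[f]<\infty$.
\end{proposition}
\begin{proof}
By \eqref{lyap2} we can fix $T\geq T_0$ with $2e^{-\gamma T}\cP_TV\leq\frac14V$. Write $U=U_T$. As the sublevel sets of $V$ are convex, it suffices to show that for $u,h\in H^s$ with $\|h\|_2=1$,
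\begin{equation}\label{dini}
\limsup_{\eps\to0}\frac{|\cP_Tf(u+\eps h)-\cP_Tf(u)|}{|\eps|}\leq\big(\tfrac12[f]+C\osc_1f\big)V(u).
\end{equation}
Note that $V(u+\eps h)\leq V(u)$ for small $\eps$. By \eqref{lip}, $\|J\|\leq\Lambda^2$. So \eqref{lyap} and \eqref{lam} give
\begin{equation}\label{VJ}
\big(\EE\,V(U(u,z))^2\|J\|^2\big)^{1/2}\leq C_TV(u)^{3/4}.
\end{equation}
For the same reason the quotients $|f(U(u+\eps h,z))-f(U(u,z))|/|\eps|$ are bounded in $L^2(\PP)$, and thus uniformly integrable. By the upper semicontinuity of $V$, their upper limit is at most $[f]V(U)\|J\|$. Hence the left side of \eqref{dini} is at most $C_T[f]V(u)^{3/4}$. This proves \eqref{dini} outside a sublevel set $K$ of $V$.

The $L^2$ closure of $K$ is compact in $L^2$ and contained in $H^s$. So it remains to prove \eqref{dini} for $u\in H^s$ in an $L^2$ neighborhood of a given point $u_*\in H^s$, with $C$ depending on $u_*$. Choose a compact set $\mathcal K\subset Y^s_T$ such that $\{u_*\}\times\mathcal K\subset\mathcal O_T$ and $C_T\PP(z\notin\mathcal K)^{1/2}\leq\frac14$. By Propositions~\ref{prop:local} and~\ref{prop:control}, we can cover $\mathcal K$ by finitely many balls in $Y^s_T$, with centers $z_k$ and radii $a_k$, and choose finite rank operators $S_k:L^2\to\mathcal H_T$ with the following property. On the set
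$$
\|u-u_*\|_2<a_k,\qquad\|z-z_k\|_{Y^s_T}<3a_k,
$$
the map $U$ is defined, has bounded derivative into $L^2$, and satisfies $\|J+BS_k\|<2e^{-\gamma T}$. Take Lipschitz functions $\psi_k\geq0$ on $Y^s_T$, supported in the balls of radius $2a_k$ about $z_k$, whose sum is at most $1$ and equals $1$ on $\mathcal K$. Put
$$
z^\eps=z+\eps\sum_k\psi_k(z)S_kh .
$$
For $\|u-u_*\|_2<\min_ka_k$, write $\cP_Tf(u+\eps h)-\cP_Tf(u)=A_1+A_2$, where
\begin{align*}
A_1&=\EE\big[f(U(u+\eps h,z))-f(U(u+\eps h,z^\eps))\big],\\
A_2&=\EE\big[f(U(u+\eps h,z^\eps))-f(U(u,z))\big].
\end{align*}
In $A_1$ we may replace $f$ by $f-f(0)$. Lemma~\ref{lem:gauss}, the Cauchy--Schwarz inequality and \eqref{lyap} then give $|A_1|\leq C|\eps|V(u)\osc_1f$.

The integrand of $A_2$, divided by $\eps$, is bounded in $L^2(\PP)$. Where all $\psi_k$ vanish this was shown above. Elsewhere $\|U(u+\eps h,z^\eps)-U(u,z)\|_2\les|\eps|$, and $V(U(u+\eps h,z^\eps))$ is bounded in $L^2(\PP)$ by Lemma~\ref{lem:gauss} and \eqref{lyap}. Moreover $U(u+\eps h,z^\eps)\to U(u,z)$ in $H^s$. Therefore
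\begin{align*}
\limsup_{\eps\to0}\frac{|A_2|}{|\eps|}&\leq[f]\,\EE\Big[V(U)\Big\|J+\sum_k\psi_k(z)BS_k\Big\|\Big]\\
&\leq[f]\,\EE\big[V(U)\big(2e^{-\gamma T}+\mathbf 1_{z\notin\mathcal K}\|J\|\big)\big]\leq\tfrac12[f]V(u),
\end{align*}
by \eqref{VJ} and the choices of $T$ and $\mathcal K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Global existence is part of Proposition~\ref{prop:lyap}. For the convergence we adapt the proof of Harris' theorem in \cite{HM2}. Iterating Proposition~\ref{prop:grad} and using \eqref{lyap2}, we find $C_3$ such that
$$
[\cP_{nT}f]\leq\tfrac12[f]+C_3\osc_1f\leq\tfrac12[f]+C_3\osc_\beta f
$$
for all $n\geq1$ and $\beta\leq1$. Let $\|f\|_*=\max(\osc_\beta f,[f]/(4C_3))$, and suppose that $\|f\|_*\leq1$. Then $[\cP_{nT}f]/(4C_3)\leq\frac34$.

The function $V$ is constant near the origin of $H^s$. So there is $\eps>0$, independent of $\beta$ and $f$, such that $f$ oscillates by at most $1$ on the ball $\|u\|_{H^s}<\eps$. Apply Proposition~\ref{prop:irr} with $A=8C_2$ to obtain a time $nT$ and a number $p_0$. Set $\beta=p_0^2/(4C_2)$. Given $u,v$, let $\Sigma=V(u)+V(v)$, and consider independent solutions starting from $u$ and $v$. If $\Sigma\leq8C_2$, both lie in the ball at time $nT$ with probability at least $p_0^2$. Hence \eqref{lyap2} gives
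$$
|\cP_{nT}f(u)-\cP_{nT}f(v)|\leq\begin{cases}2-\frac12p_0^2+\frac12\beta\Sigma,&\Sigma\leq8C_2,\\[2pt] 2+\frac34\beta\Sigma,&\Sigma>8C_2.\end{cases}
$$
In both cases the bound is at most $\alpha(2+\beta\Sigma)$ for a fixed $\alpha\in[\frac34,1)$. Thus $\|\cP_{nT}f\|_*\leq\alpha\|f\|_*$. Iterating and using \eqref{lyap2} again, we obtain, for $f$ bounded and Lipschitz on $L^2$,
\begin{equation}\label{two}
|\cP_tf(u)-\cP_tf(v)|\les e^{-ct}\big(V(u)+V(v)\big)\big(\|f\|_\infty+\operatorname{Lip}f\big).
\end{equation}

Take $u=u_0$ and average \eqref{two} in $v$ over the law of $u(t')$, $t'\geq T_0$. This shows that the laws of $u(t)$ are Cauchy, at an exponential rate, in the bounded Lipschitz metric on probability measures on $L^2$. By \eqref{two} their limit $\mu$ does not depend on $u_0$. Taking $u_0=0$, we see that it does not depend on $s$. We obtain \eqref{mix} with $C\les V(u_0)$. If we construct $V$ with an exponent $s'\in(\frac25,s)$, it is bounded on bounded subsets of $H^s$, which gives the stated uniformity. The exponential moment follows from \eqref{lyap2} and the lower semicontinuity of the $H^s$ norm on $L^2$.

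In particular $\mu(H^s)=1$, so the laws also converge weakly on $H^s$ equipped with the $L^2$ metric. By Proposition~\ref{prop:local} i), $\cP_tf$ is continuous in this metric. Hence
$$
\int\cP_tf\,d\mu=\lim_{t'\to\infty}\cP_{t'+t}f(0)=\int f\,d\mu,
$$
and $\mu$ is stationary. Finally, $\cP_tf\to\int f\,d\mu$ pointwise and boundedly on $H^s$. Integrating against any stationary measure shows that this measure is $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flux}]
i) Let $\nu_0$ be the law of $\sqrt{\theta/2\pi}\sum_n\xi_n\la n\ra^{-1}e^{inx}$, where the $\xi_n$ are independent standard complex Gaussians. The Gibbs measure $\nu$ has density proportional to the bounded function
$$
\varrho(u)=\exp\Big(-\theta^{-1}\int_\T\big((q-1)|u|^2+|u|^4\big)\Big)
$$
with respect to $\nu_0$. As in \cite{Bo2}, we use a Galerkin approximation. Consider on $\Pi_NL^2$ the system
$$
du=-\Pi_N(i+\Gamma)\Pi_NG(u)\,dt+\sqrt\theta\sum_j\Pi_N\chi_jD^{-1}dW_j .
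$$
This is a finite dimensional Langevin equation. It does not explode, since its generator applied to $H$ is at most $C_N(1+H)$, and it preserves $e^{-H/\theta}du$. Up to normalization, that measure is the image of $\varrho(\Pi_Nu)\,d\nu_0$ under $\Pi_N$. The operators $\Pi_N$ converge strongly to the identity on $L^2$, $L^4$ and $L^{4/3}$. So the estimates of Proposition~\ref{prop:local} are uniform in $N$, and for $u_0\in H^s$ the Galerkin solutions with data $\Pi_Nu_0$ converge almost surely in $Y^0_T$ to the global solution of \eqref{nls}. By bounded convergence $\nu$ is stationary. Hence $\nu=\mu$.

ii) In this part the implicit constants may grow polynomially in $\|u\|_{H^s}$; such constants are $\mu$-integrable. We have $\|u\|_{(\kappa)}=O(\kappa^{1-s})$, and by \eqref{order},
\begin{equation}\label{Gj}
\|\Gamma_jG(u)-\chi_j^2u\|_{H^1}=O(1).
\end{equation}
By \eqref{ito} and stationarity, $\sum_{j=0}^\ell\int\cL_j\Phi\,d\mu=0$ for $\Phi=E_\kappa$ and for $\Phi=P_\kappa$.

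For any smooth $\phi$, formulas \eqref{dP}, \eqref{L0P} and \eqref{hn} give
$$
\sum_{j=0}^\ell\cL_jP_\kappa=2\int\phi'|\p Iu|^2+O(\kappa^{1-s}).
$$
Let $t_\kappa$ be the mean value of $\Theta_\kappa$ on $\T$. It follows that for every smooth $\psi$,
\begin{equation}\label{flat}
\int_\T\psi\,\Theta_\kappa=t_\kappa\int_\T\psi+O(\kappa^{-s}).
\end{equation}

Next, the commutator bound in \eqref{ident} gives, with $\omega(n)=n^2\kappa^2/(n^2+\kappa^2)$,
$$
\sum_n\|\p Ih_n\|_2^2=\frac{\|\chi_j\|_2^2}{2\pi}\sum_n\frac{\omega(n)}{\la n\ra^2}+O(\log\kappa)=\frac\kappa2\|\chi_j\|_2^2+O(\log\kappa).
$$
Let $\Phi$ be either $E_\kappa$ or $H\circ I_\kappa$. The functional $\Phi-\|\p Iu\|_2^2$ has first derivative $O(\|h\|_2)$ and second derivative $O(\|h\|_\infty^2)$, uniformly in $\kappa$. So \eqref{Lj}, \eqref{Gj} and \eqref{ident} yield
$$
\cL_j\Phi=\kappa\theta_j\|\chi_j\|_2^2-2\int\chi_j^2|\p Iu|^2+O(\kappa^{1-s}),\qquad1\leq j\leq\ell .
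$$
By \eqref{flat},
$$
\kappa^{-1}\int\cL_j\Phi\,d\mu=(\theta_j-t_\kappa)\|\chi_j\|_2^2+O(\kappa^{-s}).
$$
Lemma~\ref{lem:nf} gives $\cL_0E_\kappa=O(\kappa^{1-s})$. Taking $\Phi=E_\kappa$ and summing over $j$, we find $t_\kappa=\bar\theta+O(\kappa^{-s})$. With \eqref{flat} this proves the first limit. Taking $\Phi=H\circ I_\kappa$ proves the second.
\end{proof}

\section{Appendix}
The first lemma is of a well known type; see \cite{La} for bounded potentials. We prove the version we need, using the Gaussian weight and the commutator computation of \cite{EKPV}.

\begin{lemma}\label{lem:uc}
Let $\psi\in C([0,T];L^2(\T))$ satisfy $|\psi_t-i\psi_{xx}|\leq a(t)|\psi|$ with $a\in L^2(0,T)$. If $\psi$ vanishes on a fixed nonempty open arc for all $t$, then $\psi=0$.
\end{lemma}
\begin{proof}
Cutting the circle inside the arc and extending by zero, we may regard $\psi$ as a function on $[0,T]\times\R$ supported in $2\leq x\leq9$. For $\lambda\geq1$ let $\varphi=\lambda x^2+\lambda^2t(T-t)$. If $v\in C_c^\infty((0,T)\times(1,10))$ and $w=e^\varphi v$, then $g:=e^\varphi(v_t-iv_{xx})=\mathcal Aw+\mathcal Sw$, where
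$$
\mathcal A=\p_t-i\p_x^2-4i\lambda^2x^2,\qquad\mathcal S=-\varphi_t+i(4\lambda x\p_x+2\lambda).
$$
The operator $\mathcal A$ is skew symmetric, $\mathcal S$ is symmetric, and
$$
[\mathcal S,\mathcal A]=-8\lambda\p_x^2+32\lambda^3x^2-2\lambda^2 .
$$
Hence $\|\mathcal Aw\|^2+\lambda^3\|w\|^2\leq\|g\|^2$, with norms in $L^2_{t,x}$. Since $\frac d{dt}\|w\|_{L^2_x}^2=2(\mathcal Aw,w)$, we get
$$
\|e^\varphi v\|_{L^\infty_tL^2_x}\leq2\lambda^{-3/4}\|e^\varphi(v_t-iv_{xx})\|_{L^2_{t,x}} .
$$
By mollification this applies to $v=\zeta(t)\psi$, where $\zeta\in C_c^\infty(0,T)$ equals $1$ on $[T/4,3T/4]$. The term containing $a$ is at most $2\lambda^{-3/4}\|a\|_{L^2}\|e^\varphi v\|_{L^\infty_tL^2_x}$, and we absorb it for large $\lambda$. The term containing $\zeta'$ then gives
$$
e^{\lambda^2T^2/4}\|\psi(T/2)\|_{L^2}\les e^{81\lambda+3\lambda^2T^2/16}.
$$
Letting $\lambda\to\infty$, we find $\psi(T/2)=0$. The same argument applies on every subinterval.
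\end{proof}

The second lemma is a Gaussian version of the measure transformation estimate used in \cite{Sh}.

\begin{lemma}\label{lem:gauss}
Let $z$ be a centered Gaussian vector in a separable Banach space $Y$, with law $\nu$. Let $E$ be a finite dimensional subspace of its Cameron--Martin space. Suppose that $g:Y\to E$ satisfies $\sup\|g\|+\operatorname{Lip}g\leq\eps$. If $\eps$ is small, then the law of $z+g(z)$ has a density $\varrho$ with respect to $\nu$, and $\|\varrho-1\|_{L^2(\nu)}\leq C\eps$. The constants depend only on $\nu$ and $E$.
\end{lemma}
\begin{proof}
Give $E$ the Cameron--Martin norm $|\cdot|$. Write $z=\xi+z'$, where $\xi$ is a standard Gaussian vector in $E$, independent of $z'$. For fixed $z'$, the map $\xi\mapsto y=\xi+g(\xi+z')$ is a bi-Lipschitz bijection of $E$, with Jacobian $1+O(\eps)$ almost everywhere. By the change of variables formula, the law of $y$ has density
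$$
(1+O(\eps))\,e^{(|y|^2-|\xi|^2)/2}=1+O\big(\eps e^{C|y|}\big)
$$
with respect to the standard Gaussian measure. This bound is uniform in $z'$, and the lemma follows by integration.
\end{proof}

\end{document}
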